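# The growth of families of aCM vector bundles on smooth projective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a(r)$ be the largest dimension of a family of indecomposable arithmetically Cohen–Macaulay (aCM) bundles of rank $r$ on a smooth complex polarized variety $(X,L)$ of dimension $n\ge2$. We prove that $a(r)$ always grows at most quadratically. For multiples $L$ of a globally generated polarization, beyond an explicit threshold, $a(r)$ equals $L^nr^2$ up to constants depending only on $n$, and simple Ulrich bundles attain this order. On every smooth surface we compute $a(r)$ exactly, for each $r\ge2$ and all large multiples of any polarization.

## 1. Introduction

A natural measure of the complexity of a category is the number of parameters on which its indecomposable objects depend. For a polarized variety, the category to be measured is the following one.

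**Definition 1.1.** A vector bundle $E$ on a smooth polarized $n$-fold $(X,L)$ is *aCM* if $H^i(E(tL))=0$ for $0<i<n$ and all $t\in\mathbb Z$. For $L$ very ample, $E$ is *Ulrich* if $H^*(E(-jL))=0$ for $1\le j\le n$. Ulrich bundles are aCM.

By Horrocks' theorem, aCM bundles on $(\mathbb P^n,\mathcal O(1))$ split. Faenzi and Pons-Llopis [FP] showed that aCM varieties outside a short list are *wild*: they carry arbitrarily large families of indecomposable aCM sheaves.

To make wildness quantitative, Ballico, Huh and Pons-Llopis [BHP] introduced the number $a_{X,L}(r)$. It is the supremum of the dimensions of the families of indecomposable aCM bundles of rank $r$ in which each isomorphism class occurs finitely often. They found lower bounds in special cases:

- at most linear in $r$ on surfaces of Kodaira dimension zero;
- of order $r^{2-2/n}$ on abelian varieties;
- quadratic on certain irregular surfaces.

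They asked how these numbers behave in general. Some positivity of $L$ is needed for any lower bound, since Anghel [A1, A2] found polarized surfaces with no Ulrich bundle, and even with no aCM bundle.

Our aim is to determine the size of $a_{X,L}(r)$. We work over $\mathbb C$, write $K=K_X$, and put $c_n=\big(20\,(n!)^2(400n)^n\big)^{-1}$.

**Theorem 1.2.** *Let $X$ be a smooth projective variety of dimension $n\ge2$. In cases 2 and 3, let $L=mH$ with $H$ ample and globally generated, and let $\tau\ge0$ be an integer such that $\tau H-K$ is nef.*

| no. | hypothesis | conclusion |
|---|---|---|
| 1 | $L$ very ample, $\ell\ge0$, $\ell L-K$ globally generated | $a_{X,L}(r)\le(n+1+\ell)^nL^nr^2$ for all $r$ |
| 2 | $m\ge5(n+1)(\tau+n+1)$ | $c_nL^nr^2\le a_{X,L}(r)\le(n+2)^nL^nr^2$ for all $r\ge n$ |
| 3 | $m\ge10^7n^3(\tau+2n+1)$ | for all multiples $r$ of some $r_0$, the lower bound in no. 2 is realized by simple Ulrich bundles |

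An aCM bundle for $L$ is aCM for every multiple of $L$. So no. 1 gives $a_{X,L}(r)=O(r^2)$ for every ample $L$. By no. 2, the supremum $a_X(r)$ over all polarizations, considered in [BHP], is infinite for $r\ge n$.

On surfaces there is an exact answer. Put
$$\gamma(L)=\chi(\mathcal O_X)+\frac{L^2-K^2}{4},$$
$$\varepsilon_r(L)=\min\Big\{r|\xi\cdot L|-\xi^2\ \Big|\ \xi\in\tfrac r2(K+L)+\operatorname{Num}(X),\ |\xi\cdot L|\le\tfrac r2L^2\Big\}.$$
The correction $\varepsilon_r(L)$ is nonnegative, and it vanishes for even $r$.

**Theorem 1.3.** *Let $X$ be any smooth projective surface, $H$ an ample divisor and $L=mH$.*

1. *For each $r\ge2$ there is $m(r)$ such that, for $m\ge m(r)$,*
$$a_{X,L}(r)=\gamma(L)\,r^2+1+p_g(X)-\varepsilon_r(L).$$
2. *There are $m_0$ and $C$, depending only on $(X,H)$, such that for $m\ge m_0$ we have $a_{X,L}(r)\le(\gamma(L)+C)r^2$ for all $r$, and $a_{X,L}(r)>\gamma(L)r^2$ for all even $r$. In particular $\limsup_r a_{X,L}(r)/r^2=L^2/4+O(1)$.*

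The upper bounds come from finite projections. In Section 2 we use the classical fact that the different annihilates $\operatorname{Ext}^1$; see [Y, Ch. 6]. In Section 4 we use Anghel's comparison of a slope filtration with the Horrocks splitting [A2].

The lower bounds in higher dimension come from kernels of general matrices, as in the wildness results of [MR]. For no. 3 we work on a cover of $(\mathbb P^1)^n$. We start from the line bundles of Eisenbud and Schreyer [ES], which Pine [P] used to build weakly Ulrich bundles, and prove a maximal rank theorem for their intermediate cohomology. The link between maximal rank and Kronecker stability appears, for global sections on $\mathbb P^n$, in [CHS]. No. 3 includes the existence of Ulrich bundles for large multiples of a polarization. This is proved for surfaces in [CH] and raised as a question in [Lo].

**Remark 1.4.** For $n\ge3$ we determine only the order of $a_{X,L}(r)$, and not the best constant. We also leave open whether $a_{X,L}(r)/r^2$ converges for fixed $L$, and the representation type of small polarizations.

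## 2. Arbitrary polarizations

Call a family *effective* if each isomorphism class occurs in it finitely often. The Kodaira–Spencer map of an effective family of bundles is injective at a general point. Otherwise we could integrate a local vector field in its kernel and obtain an analytic curve along which the family is constant. So no. 1 follows from the next proposition.

**Proposition 2.1.** *Under the hypotheses of no. 1, aCM bundles $E,F$ satisfy*
$$\operatorname{ext}^1(E,F)\le(n+1+\ell)^nL^n\operatorname{rk}E\operatorname{rk}F.$$

*Proof.* Let $\pi:X\to\mathbb P^n$ be a finite linear projection, with ramification divisor $R\sim K+(n+1)L$. Since $\pi^!=\pi^*(-)\otimes\mathcal O(R)$, adjunction gives maps
$$E(-R)\longrightarrow\pi^*\pi_*E\longrightarrow E.\tag{1}$$
Their composite is multiplication by the different, a section of $\mathcal O(R)$ that is nonzero where $\pi$ is étale. By Horrocks' theorem the middle term is a sum of powers of $L$.

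Put $k=n+1+\ell$. Consider the vector space of sections $x\in H^0(kL)$ such that $x:E(-kL)\to E$ factors through a sum of powers of $L$. Varying $\pi$ and multiplying by sections of $\ell L-K$, we see that this space has no base points. Choose general members $x_1,\dots,x_n$, and let $X_i$ be the zero locus of the first $i$ of them.

Put $\mathcal F=E^\vee\otimes F$. For $i\le n-2$ the bundle $F|_{X_i}$ is aCM, so $x_{i+1}$ annihilates $\bigoplus_tH^1(X_i,\mathcal F(tL))$. Hence the restriction maps
$$H^1(X,\mathcal F)\to H^1(X_1,\mathcal F)\to\dots\to H^1(X_{n-1},\mathcal F)$$
are injective. The image is annihilated by $x_n$, so it lies in the image of the coboundary from $H^0(X_n,\mathcal F(kL))$. This last space has dimension $k^nL^n\operatorname{rk}\mathcal F$. ∎

## 3. Multiples of a polarization

Let $H,\tau$ be as in Theorem 1.2. Put $e=H^n$ and $s=\tau+n+1$. Fix a finite map $\pi:X\to\mathbb P^n$ given by $x_0,\dots,x_n\in H^0(H)$. By Kodaira vanishing, the rank $e$ bundles $V=\pi_*\mathcal O_X$ and $V^\vee=\pi_*\mathcal O_X(K+(n+1)H)$ are $s$-regular.

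**Remark 3.1.** We use Kac's theorem on the fundamental region [K]. Take a connected acyclic quiver and a positive dimension vector $(d_v)$. Suppose that, at every vertex $v$, the number $2d_v$ is smaller than the sum of the dimensions at the other ends of the arrows at $v$. Then a general representation has only scalar endomorphisms. Consequently, a general slice of any nonempty open set of representations is an effective family of such representations, of dimension
$$1-\sum_vd_v^2+\sum_{v\to v'}d_vd_{v'}.$$

*Proof of Theorem 1.2, no. 2.* The divisor $L$ is very ample and $L-K$ is globally generated, by [La, Example 1.8.23]. So the upper bound is no. 1 with $\ell=1$.

Put $d=\lfloor(m-\tau-2)/(n+1)\rfloor$, $\beta=\lfloor r/n\rfloor$ and $\alpha=r+\beta$. Then $(n+1)\beta\le\alpha\le(2n+1)\beta$. Let $G$ be the kernel of a general map $\mathcal O_X^\alpha\to\mathcal O_X(dH)^\beta$. The map is surjective, so $G$ is a bundle of rank $r$. For $t<-d$, Kodaira vanishing shows that $G(tH)$ has no intermediate cohomology.

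Now specialize the map to $\beta$ copies of $(x_0^d,\dots,x_n^d)$, completed by zeros. By the Koszul complex, the kernel twisted by $tH$ has no higher cohomology for $t>nd+\tau$. The same holds for $G$, by semicontinuity and Castelnuovo–Mumford regularity. Since $m-d-1>nd+\tau$, the bundle $G(-(d+1)H)$ is aCM for $L$.

We have $H^0(-dH)=H^1(-dH)=0$. So the morphisms between such kernels are the morphisms between the corresponding representations of the Kronecker quiver with $N=h^0(dH)$ arrows. Moreover $d\ge4s$, $d-s\ge m/(2n+2)$, and $V$ contains $\mathcal O(-s)^e$. Therefore
$$N\ge e\binom{d-s+n}{n}\ge\max\Big\{4n+4,\ \frac{L^n}{n!\,(2n+2)^n}\Big\}.$$
Remark 3.1 gives an effective family of simple aCM bundles of dimension at least
$$\alpha\beta(N-2n-2)\ge Nr^2/4n\ge c_nL^nr^2.\qquad∎$$

## 4. Surfaces

In this section $X$ is a surface and $L=mH$ is very ample. Stability means slope stability with respect to $H$. The letter $C$ denotes constants depending only on $(X,H)$.

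Put $\sigma=K^2-8\chi(\mathcal O_X)$. For a torsion-free sheaf $F$, put $\nu=c_1/\operatorname{rk}$ and $\Delta=\nu^2/2-\operatorname{ch}_2/\operatorname{rk}$. Riemann–Roch reads
$$\chi(F)=\operatorname{rk}F\,\big(\tfrac12(\nu-K/2)^2-\sigma/8-\Delta\big).\tag{2}$$
Let $b$ be the component of $\nu-K/2$ orthogonal to $H$. Put $\|b\|^2=-b^2$ and $D(F)=\Delta+\|b\|^2/2$.

The argument for the first lemma is Anghel's [A2].

**Lemma 4.1.** *Suppose an aCM bundle $E$ of rank $r$ has a filtration with torsion-free factors $E_i$, of ranks $r_i$ and non-increasing slopes. Then $\sum r_iD(E_i)\le r(L^2-\sigma)/8$.*

*Proof.* Take a finite projection $\pi:X\to\mathbb P^2$ defined by $L$. Write $\pi_*E=\bigoplus\mathcal O(a_k)$ and $V_i=\pi_*E_i$. The slopes of the $V_i$ are non-increasing, and their polygon lies below the Harder–Narasimhan polygon of $\pi_*E$. By convexity, $\sum\operatorname{rk}V_i\,\mu(V_i)^2\le\sum a_k^2$. Equivalently, $\sum r_i\Delta(V_i)\le0$.

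The sheaves $E_i$ and $V_i$ have the same Hilbert polynomial. Computing its minimum by (2) on $X$ and on $\mathbb P^2$ gives $D(E_i)+\sigma/8=L^2(\Delta(V_i)+1/8)$. Multiply by $r_i$ and sum. ∎

The constant in the next estimate does not depend on the ranks.

**Lemma 4.2.** *If $F,F'$ are torsion-free and semistable with $\mu(F')\ge\mu(F)$, then*
$$\operatorname{ext}^1(F,F')\le\operatorname{rk}F\operatorname{rk}F'\,\big(\Delta+\Delta'+\tfrac34\|b-b'\|^2+C\big).$$

*Proof.* Fix a finite map $\pi_0:X\to\mathbb P^2$ given by a multiple of $H$, and write $(t)$ for the corresponding twists. The sheaf $\mathcal G=\mathcal Hom(F,F')$ is semistable. Put $W=\pi_{0*}\mathcal G$. Pullback preserves semistability, so adjunction and duality show that all Harder–Narasimhan slopes of $W$ are within $C$ of $\mu(W)$.

Let $W'\subset W$ be the subsheaf generated by global sections. Restricting $W'$ to a general line gives
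$$h^0(W)-h^0(W(-1))\le\deg W'+\operatorname{rk}W'.\tag{3}$$
Suppose $\mu_{\min}(W)\ge-1$. Then the right side of (3) is at most
$$\deg W+\operatorname{rk}W=\chi(F,F')-\chi(F,F'(-1)).$$
By Serre duality $\operatorname{ext}^2(F,F')\le\operatorname{ext}^2(F,F'(-1))$. Hence $\operatorname{ext}^1(F,F')\le\operatorname{ext}^1(F,F'(-1))$.

Twisting $F'$ does not change $\Delta'$ or $b'$, so we may assume $|\mu(F')-\mu(F)|\le C$. Summing (3) over boundedly many twists then gives $\hom(F,F')\le C\operatorname{rk}\mathcal G$. The same bound holds for $\operatorname{ext}^2(F,F')=\hom(F',F(K))$. Finally, Riemann–Roch gives
$$-\chi(F,F')\le\operatorname{rk}\mathcal G\,\big(\Delta+\Delta'+\tfrac12\|b-b'\|^2+C\|b-b'\|+C\big),$$
and the lemma follows. ∎

**Proposition 4.3.** *An irreducible effective family of aCM bundles of rank $r$ has dimension at most $r^2(L^2-\sigma)/4+Cr^2$. If its general member is not stable, its dimension is at most $r(2r-1)(L^2-\sigma)/8+Cr^2$.*

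*Proof.* In the stable case, apply Lemmas 4.1 and 4.2 to the trivial filtration.

Otherwise, after a dominant quasi-finite base change, the family has a flat filtration with at least two torsion-free semistable factors $E_i$ of non-increasing slopes. The Kodaira–Spencer map factors through the filtered group $\operatorname{Ext}^1_-(E,E)$. This group has dimension at most $\sum_{i\le j}\operatorname{ext}^1(E_j,E_i)$; see [HL, §2.A].

We have $\sum_{i<j}r_ir_j\|b_i-b_j\|^2\le r\sum r_i\|b_i\|^2$. So Lemma 4.2 bounds the dimension of the family by
$$\sum r_i(r+r_i)\Delta_i+\tfrac34r\sum r_i\|b_i\|^2+Cr^2\le(2r-1)\sum r_iD(E_i)+Cr^2.$$
Here we used $r_i\le r-1$ and Bogomolov's inequality $\Delta_i\ge0$. Lemma 4.1 finishes the proof. ∎

We need the theorem of Gieseker–Li and O'Grady; see [OG] and [HL, Ch. 9]. Given $r\ge2$, there is $\Delta_0$ with the following property. For every determinant and every $c_2$ with $\Delta\ge\Delta_0$, the moduli space of stable torsion-free sheaves of rank $r$ is nonempty and irreducible of dimension $2r^2\Delta-(r^2-1)\chi(\mathcal O_X)$, and its general point is locally free. One $\Delta_0$ serves for all determinants, since $\operatorname{Pic}X/r\operatorname{Pic}X$ is finite. When the determinant varies, the dimension becomes
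$$2r^2\Delta-r^2\chi(\mathcal O_X)+1+p_g.\tag{4}$$

*Proof of Theorem 1.3.* Fix $r\ge2$. For $\xi$ as in the definition of $\varepsilon_r(L)$, let $\xi_\perp$ be its component orthogonal to $H$. Then
$$r|\xi\cdot L|-\xi^2\ge\tfrac r2|\xi\cdot L|+\|\xi_\perp\|^2.$$
The coset containing $\xi$ depends only on the parity of $m$, so $\varepsilon_r(L)=O(m)$. A minimizer therefore has bounded $\xi\cdot H$, and it minimizes $\|\xi_\perp\|$ for that value of $\xi\cdot H$. Thus the minimizers lie in a finite set independent of $m$.

*Upper bound.* The asserted value is $r^2L^2/4+O(m)$. For large $m$ we may therefore discard the families whose general member is not stable, by Proposition 4.3. We may also discard the stable families with $\Delta<\Delta_0$, by Lemma 4.2.

For a remaining bundle $E$, put $\xi=c_1(E)-\frac r2(K+3L)$. After twisting by a power of $L$ we have $|\xi\cdot L|\le rL^2/2$. Since $E$ is aCM, both $\chi(E(-L))$ and $\chi(E(-2L))$ are nonnegative. By (2),
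$$2r^2\Delta\le\xi^2-r|\xi\cdot L|+r^2(L^2-\sigma)/4.\tag{5}$$
Substituting in (4) gives the upper bound in (1).

*Lower bound.* We use elementary modifications, as in [CH] and [P]. Take a minimizer $\xi$, and define $\Delta$ by equality in (5). Let $M_\pm$ be the moduli spaces with invariants $(\pm\xi,\Delta)$, with determinants whose sum is $r(K+3L)$. On $M_\pm$ we have
$$\chi(E(-L))=\chi_\pm:=\max(\pm\xi\cdot L,0)=O(m).$$

Put $t=\lfloor m/2\rfloor$. The first Chern class of $E(-L-tH)$ lies in a finite set independent of $m$. Choose, once and for all, stable bundles $F$ with the corresponding determinants. For large $m$, the bundles $F(tH)$ and $F(tH+L)$ have no higher cohomology, and $h^0(F(tH))\ge\chi_\pm$.

Choose $h^0(F(tH))-\chi_\pm$ quotients of length one, at distinct points, imposing independent conditions on $H^0(F(tH))$. Let $T\subset F(tH)$ be the kernel. Then $T(L)\in M_\pm$, and neither $T$ nor $T(L)$ has higher cohomology. By irreducibility and regularity, a general $E\in M_\pm$ satisfies $H^1(E(jL))=0$ for all $j\ge-1$.

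The involution $E\mapsto E^\vee(K+3L)$ exchanges dense open subsets of $M_+$ and $M_-$. By Serre duality the vanishing also holds for $j\le-2$, so a general $E$ is aCM. Being aCM is an open condition, so we may let the determinant vary. Now (4) proves (1).

The upper bound in (2) is Proposition 4.3. For the lower bound, take $m\ge m(2)$ with $\gamma(L)>0$. The case $r=2$, $\xi=0$ gives pairwise non-isomorphic stable aCM bundles $E_1,E_2,\dots$ of the same slope, with $\chi(E_i,E_j)=-4\gamma(L)$. Starting from $E^{(1)}=E_1$, choose nonsplit extensions
$$0\to E^{(k-1)}\to E^{(k)}\to E_k\to0.$$
There are no nonzero maps between the outer terms in either direction, so $E=E^{(k)}$ is simple by induction. At $E$, the moduli space of simple bundles has dimension at least
$$\operatorname{ext}^1(E,E)-\operatorname{ext}^2(E,E)=1+\gamma(L)(2k)^2.\qquad∎$$

## 5. Ulrich bundles in arbitrary dimension

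We keep $H,\tau,e,s,\pi,V$ from Section 3, and put $w=s+n=\tau+2n+1$.

Let $Z=(\mathbb P^1)^n$, and let $\rho:Z\to\mathbb P^n$ be the quotient by $\mathfrak S_n$ followed by a general automorphism. The fibre product $Y=X\times_{\mathbb P^n}Z$ is smooth by Kleiman transversality, and connected by the Fulton–Hansen theorem. Denote its projections by $p:Y\to X$ and $q:Y\to Z$.

On $Y$ and $Z$, we write $(k)$ for the twist by $\mathcal O(k,\dots,k)$. For $u\in\mathbb Z^n$, we write $\langle u\rangle$ for the twist by $\mathcal O(u_1-1,\dots,u_n-1)$. An integer added to a vector is added to each coordinate.

Let $M$ be $\mathcal O_Y$ or $\omega_{Y/Z}$. Then $W=q_*M$ is $\rho^*V$ or $\rho^*V^\vee$. By regularity, $W$ has a left resolution by sums of $\mathcal O(-s),\dots,\mathcal O(-w)$, and a right resolution
$$0\to W\xrightarrow{\ \kappa\ }\mathcal O(s)^N\to\mathcal O(s+1)^{N_1}\to\dots\to\mathcal O(w)^{N_n}\to0.\tag{6}$$
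Put $\mathrm H(u)=H^*(Y,M\langle u\rangle)$ and $h(u)=\dim\mathrm H(u)$. Serre duality replaces $u$ by $-u$ and exchanges the two choices of $M$.

**Lemma 5.1.** *Suppose that all $|u_i|>w$. Then $\mathrm H(u)$ is concentrated in degree $\#\{i\mid u_i<0\}$, and*
$$e\prod(|u_i|-w)\le h(u)\le e\prod(|u_i|+w).$$
*Moreover, pushing forward to the $i$-th factor identifies $\mathrm H(u)$ with $H^*\big(\mathbb P^1,\bigoplus\mathcal O\langle u_i+c\rangle\big)$, where all $|c|\le w$.*

*Proof.* Call a bundle on a power of $\mathbb P^1$ *narrow* if it has finite left and right resolutions by sums of $\mathcal O(c)$ with $|c|\le w$. On $\mathbb P^1$, a narrow bundle is itself such a sum. In particular this describes the restriction of a narrow bundle to a coordinate line.

Twist a narrow bundle by $\langle u_i\rangle$ in one factor and push forward along that factor. The bundle and all terms of its resolutions have direct images in the same single degree. So the direct image is narrow, and the rank is multiplied by a number between $|u_i|-w$ and $|u_i|+w$. Now iterate. ∎

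Next we need a discrete version of the logistic isoperimetric inequality of Bobkov and Houdré [BH]. For a nonzero integer $u$, let $I(u)$ be $\{0,\dots,u-1\}$ if $u>0$, and $\{u,\dots,-1\}$ if $u<0$. For vectors put $I(u)=\prod I(u_i)$.

Suppose $u_i\le u_i'$ and $u_iu_i'>0$ for all $i$. We say that $v\in I(u)$ and $v'\in I(u')$ are *related* if $0\le v_i'-v_i\le u_i'-u_i$ for all $i$. For $\Sigma\subset I(u)$, let $\Sigma^+\subset I(u')$ be the set of points related to a point of $\Sigma$. We write $\mu$ for the density of a subset in its box.

**Lemma 5.2.** *Let $\lambda\ge1$ satisfy $\max(u_i'/u_i,u_i/u_i')\ge\lambda$ for all $i$. Then $\mu(\Sigma^+)\ge\phi(\mu(\Sigma))$, where $\phi(x)=\lambda x/(1+(\lambda-1)x)$.*

*Proof.* Equivalently, two sets of densities $x,x'$ with no related pair satisfy $\lambda xx'\le(1-x)(1-x')$. This statement is unchanged by $(u,u')\mapsto(-u',-u)$. We use induction on $n$, starting from the trivial case $n=0$. By the symmetry we may assume $u_n>0$. Put $\eta=u_n'-u_n$.

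Let $f(v)$ be the density of the slice of $\Sigma$ with last coordinate $v$. Put $y=\max f$, and write $\mu(\Sigma)=yz$ with $0\le z\le1$. By induction and the concavity of $\phi$,
$$u_n'\,\mu(\Sigma^+)\ge\sum_{v'}\max_{0\le v'-v\le\eta}\phi(f(v))\ge\sum_v\phi(f(v))+\eta\,\phi(y)\ge\phi(y)(u_nz+\eta).$$
Hence $\mu(\Sigma^+)\ge\phi(y)\big(1-(1-z)/\lambda\big)\ge\phi(y)\phi(z)$. Finally, $\phi(y)\phi(z)\ge\phi(yz)$ follows from $(\lambda-1)(1-y)(1-z)\ge0$. ∎

The following proposition is the main step. Its hypotheses do not involve the degree $e$.

**Proposition 5.3.** *Let $a,b\in\mathbb Z^n$ with all $a_ib_i>0$. Put $\epsilon=\sum_iw/\min(|a_i|,|b_i|)$, and assume*
$$b_i-a_i\ge100\,\epsilon\max(|a_i|,|b_i|)\quad\text{for all }i.$$
*Let $S=H^0(Y,q^*\mathcal O(b-a))$. Then every subspace $U\subset\mathrm H(a)$ satisfies*
$$\frac{\dim SU}{h(b)}\ge\frac{\dim U}{h(a)}.$$

*Proof.* The hypothesis forces $\epsilon<1/100$ and $b_i-a_i\ge100w$. Put $x=\dim U/h(a)$ and $x'=\dim SU/h(b)$. We first assume $x\le2/3$.

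*Step 1: passing to a split bundle.* By (6) and Lemma 5.1, every map $W\to W(2w)$ factors through $\kappa$. Hence $\dim\kappa U\ge\dim fU$ for every $f\in H^0(\mathcal O_Z(2w))$. We choose $f$ as a product of forms of degree $2w$ on the factors, one factor at a time, using Lemma 5.1.

If $a_i>0$, any nonzero form acts injectively. If $a_i<0$, the kernels of $\lfloor(|a_i|-w)/2w\rfloor$ pairwise coprime forms are linearly independent. So one of these forms kills at most a fraction $3w/|a_i|$ of a given subspace. Altogether,
$$\dim\kappa U\ge(1-3\epsilon)\dim U.\tag{7}$$

Let $\mathcal D$ be the space of maps $\iota:\mathcal O(s)^N\to W(2w)$ such that $\iota\kappa$ is multiplication by a section of $\mathcal O_Y(2w)$. Work at the generic point of $Z$, with field $\mathbb K=\mathbb C(Z)$. We claim that
$$\mathcal D\,\zeta\ \text{ spans }W_{\mathbb K}\ \text{ for every }0\ne\zeta\in\mathbb K^N.\tag{8}$$
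If $\zeta\in\kappa(W_{\mathbb K})$, this holds because $W_{\mathbb K}$ is a line over the field $\mathbb C(Y)$, and the sections of $\mathcal O_Y(2w)$ span that field over $\mathbb K$. Otherwise $\zeta$ has nonzero image in the next term of (6). The maps factoring through that term belong to $\mathcal D$, and they suffice because $W(2w-s-1)$ is globally generated.

*Step 2: initial terms.* Extend scalars to $\mathbb K$. Choose affine coordinates $t_i$ on the factors, centred at the tautological $\mathbb K$-point of $Z$. The space $H^*(\mathcal O_Z\langle u\rangle)$ has the Čech basis $t^v$, $v\in I(u)$. Multiplication by a monomial adds exponents, and gives zero when the result leaves the target box.

Taking lexicographically lowest terms replaces $\kappa U$ by a space $\bigoplus t^vU_v$ of the same dimension, with $v\in I(a+s)$ and $U_v\subset\mathbb K^N$. A nonzero product of lowest terms is the lowest term of the product. Put $\Sigma_l=\{v\mid\dim U_v\ge l\}$.

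Suppose $\mu(\Sigma_1)\le3/4$. Multiplying only by monomials gives
$$\dim SU\ge\dim\kappa(SU)\ge\sum_l|\Sigma_l^+|,$$
where the sets $\Sigma_l^+$ are taken in $I(b+s)$. Lemma 5.2 applies with $\lambda=1+60\epsilon$, and gives $\mu(\Sigma_l^+)\ge(1+10\epsilon)\mu(\Sigma_l)$. By (7) and Lemma 5.1,
$$x'\ge(1+10\epsilon)(1-3\epsilon)(1-2\epsilon)^2x\ge x.$$

Suppose instead $\mu(\Sigma_1)>3/4$. For $\iota\in\mathcal D$ and a form $f$ of degree $b-a-2w$, the operator $f\kappa\iota$ maps $\kappa U$ into $\kappa(SU)$. Take $\Sigma_1^+$ in the box $I(b+s-2w)$. By Lemma 5.2 with $\lambda=1$, it has density greater than $3/4$. At most a fraction $3\epsilon$ of this box lies outside $I(b+s)$. By (8), at each remaining point of $\Sigma_1^+$ the lowest coefficients of $\kappa(SU)$ span a space of dimension at least $e$. Thus
$$x'\ge(3/4-3\epsilon)(1-3\epsilon)>2/3\ge x.$$

*Step 3: duality.* Suppose $x>2/3$ and $x'<x$. Then $(SU)^\perp$ contains a subspace whose relative dimension lies in $(1-x,2/3]$. Its product with $S$ lies in $U^\perp$, which has relative dimension $1-x$. This contradicts the case already proved, applied to $(-b,-a)$ and the other choice of $M$. ∎

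**Remark 5.4.** We use the following form of the noncommutative rank theorem [FR, IQS]. Let $\mathcal S\subset\operatorname{Hom}(P,Q)$ be a linear space of maps between finite-dimensional complex vector spaces. If $\dim\mathcal SU\ge\dim U$ for all $U\subset P$, then for some $k$ the space $\mathcal S\otimes\operatorname{Mat}_k$ contains an injective map $P^k\to Q^k$.

*Proof of Theorem 1.2, no. 3.* Take $M=\mathcal O_Y$. Put $d=\lfloor m/100n\rfloor$ and $z=(m,2m,\dots,nm)$, and let $\mathbf e_k$ be the standard basis vectors. Define
$$A=\mathcal O_Y\langle z+d\rangle,\qquad B_k=\mathcal O_Y\langle z+2d+10nd\,\mathbf e_k\rangle\quad(1\le k\le n).$$

*The Ulrich condition.* For $1\le j,k\le n$, consider $a=z+d-jm$ and $b=a+d+10nd\,\mathbf e_k$. Their $j$-th coordinates are at least $d$. Their other coordinates have the sign of $i-j$ and absolute value at least $0.89m$. All coordinates have absolute value at most $nm$. Thus $\epsilon\le2w/d$, and the bound on $m$ gives $d^2\ge200nmw$. So Proposition 5.3 applies.

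By Lemma 5.1, the ratios $\theta_{jk}=h(b)/h(a)$ satisfy
$$\theta_{jk}\le3\quad(j\ne k),\qquad9n\le\theta_{kk}\le12n.$$
Consider the system $\sum_k\theta_{jk}y_k=1$ for $1\le j\le n$. In the unknowns $\theta_{kk}y_k$ it is the fixed point equation of a contraction of $[2/3,1]^n$. So it has a rational solution with $1/18n\le y_k\le1/9n$.

Choose a sufficiently divisible integer $\alpha$. Put $\beta_k=\alpha y_k$, $\mathcal A=A^\alpha$ and $\mathcal B=\bigoplus B_k^{\beta_k}$. For each $j$, the spaces $H^*(\mathcal A(-jm))$ and $H^*(\mathcal B(-jm))$ then have the same dimension.

Let $U\subset H^*(\mathcal A(-jm))$, and let $U_0\subset\mathrm H(a)$ be the span of the components of its elements. By Proposition 5.3,
$$\dim\big(\operatorname{Hom}(\mathcal A,\mathcal B)\,U\big)\ge\sum_k\beta_k\theta_{jk}\dim U_0=\alpha\dim U_0\ge\dim U.$$
Apply Remark 5.4 and replace $\alpha$ by a multiple. Then a general $\Phi:\mathcal A\to\mathcal B$ induces isomorphisms on cohomology at all $n$ twists. It is also surjective, since $\mathcal Hom(\mathcal A,\mathcal B)$ is globally generated and $\alpha-\sum\beta_k\ge n$.

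Put $G_\Phi=\ker\Phi$. Then $E_\Phi=p_*G_\Phi$ is an Ulrich bundle on $(X,L)$, of rank $r=n!\,(\alpha-\sum\beta_k)$.

*Morphisms.* Let $R$ be the ramification divisor of $p$, so that $\mathcal O(R)=\mathcal O_Y(n-1)$. We claim that, for $\alpha$ sufficiently divisible and $\Phi$ general,
$$\operatorname{Hom}(g^*G_\Phi(-R),A)=0\quad\text{for all }1\ne g\in\mathfrak S_n.\tag{9}$$
Write $A(R)\otimes g^*A^\vee=\mathcal O_Y\langle c\rangle$ and $A(R)\otimes g^*B_k^\vee=\mathcal O_Y\langle c^k\rangle$. Then
$$c_i=(i-g(i))m+n,\qquad c^k=c-d-10nd\,\mathbf e_{g^{-1}(k)}.$$
Some $c_i$ is negative, so $H^0(\mathcal O_Y\langle c\rangle)=0$. The group in (9) is therefore the kernel of the map
$$\bigoplus_kH^1(\mathcal O_Y\langle c^k\rangle)^{\beta_k}\longrightarrow H^1(\mathcal O_Y\langle c\rangle)^\alpha$$
induced by the transpose of $g^*\Phi$.

By Lemma 5.1, the source vanishes unless exactly one index satisfies $g(i)\ge i$. This happens only when $g(1)=n$ and $g(i)=i-1$ for $i>1$. In that case Proposition 5.3 applies to each pair $(c^k,c)$, and $h(c^k)\le2h(c)$.

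Given a subspace $U$ of the source, let $U_k\subset\mathrm H(c^k)$ be the span of its components. The images of $U$ under all the maps span a space of dimension at least
$$\tfrac\alpha2\max_k\dim U_k\ge\sum\beta_k\dim U_k\ge\dim U.$$
Remark 5.4 now proves (9).

Apply (1) to $p$, and pull back by the elements of $\mathfrak S_n$. This gives maps $g^*G_\Phi(-R)\to p^*p_*G_\Phi$. Those with $g\ne1$ generically span the kernel of $p^*p_*G_\Phi\to G_\Phi$. Since $G_{\Phi'}\subset A^\alpha$, (9) implies
$$\operatorname{Hom}_X(E_\Phi,E_{\Phi'})=\operatorname{Hom}_Y(G_\Phi,G_{\Phi'}).$$
By Kodaira vanishing, $\operatorname{Hom}(\mathcal B,\mathcal A)=\operatorname{Ext}^1(\mathcal B,\mathcal A)=0$. Also $\operatorname{Hom}(B_k,B_l)=0$ for $k\ne l$. So these morphisms are exactly the morphisms from $\Phi$ to $\Phi'$, viewed as representations of the quiver with one source and $n$ sinks. The number of arrows to the $k$-th sink is
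$$\hom(A,B_k)\ge e(d/2)^n\ge L^n/(400n)^n.$$

*Counting parameters.* Remark 3.1 applies to the dimension vector $(\alpha,\beta_1,\dots,\beta_n)$. It gives an effective family of simple Ulrich bundles of dimension at least
$$\alpha^2\Big(\frac{L^n}{18\,(400n)^n}-2\Big)\ge\frac{\alpha^2L^n}{20\,(400n)^n}\ge c_nL^nr^2.$$
All the open conditions imposed on $\Phi$ are preserved by direct sums. Hence the same conclusion holds for every multiple of $r$. ∎

## References

[A1] C. Anghel, *Smooth counterexamples to the Eisenbud–Schreyer–Weyman Ulrich existence problem*, arXiv:2609.02718.

[A2] C. Anghel, *Polarized varieties without arithmetically Cohen–Macaulay bundles and section rings without graded maximal Cohen–Macaulay modules in characteristic zero*, arXiv:2609.15589.

[BHP] E. Ballico, S. Huh, J. Pons-Llopis, *aCM vector bundles on projective surfaces of nonnegative Kodaira dimension*, arXiv:1807.08918.

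[BH] S. Bobkov, C. Houdré, *Some connections between isoperimetric and Sobolev-type inequalities*, Mem. Amer. Math. Soc. 129 (1997).

[CH] I. Coskun, J. Huizenga, *Brill–Noether problems, Ulrich bundles and the cohomology of moduli spaces of sheaves*, Mat. Contemp. 47 (2020).

[CHS] I. Coskun, J. Huizenga, G. Smith, *Stability and cohomology of kernel bundles on projective space*, arXiv:2204.10247.

[ES] D. Eisenbud, F.-O. Schreyer, *Betti numbers of graded modules and cohomology of vector bundles*, J. Amer. Math. Soc. 22 (2009).

[FP] D. Faenzi, J. Pons-Llopis, *The Cohen–Macaulay representation type of arithmetically Cohen–Macaulay varieties*, arXiv:1504.03819.

[FR] M. Fortin, C. Reutenauer, *Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank*, Sém. Lothar. Combin. 52 (2004).

[HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge University Press, 2010.

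[IQS] G. Ivanyos, Y. Qiao, K. V. Subrahmanyam, *Non-commutative Edmonds' problem and matrix semi-invariants*, Comput. Complexity 26 (2017).

[K] V. Kac, *Infinite root systems, representations of graphs and invariant theory*, Invent. Math. 56 (1980).

[La] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.

[Lo] A. F. Lopez, *On the existence of smooth varieties of any dimension carrying no Ulrich bundles for some very ample line bundle*, arXiv:2609.06678.

[MR] R. M. Miró-Roig, *On the representation type of a projective variety*, arXiv:1303.2068.

[OG] K. O'Grady, *Moduli of vector bundles on projective surfaces: some basic results*, Invent. Math. 123 (1996).

[P] J. Pine, *Existence of Ulrich bundles on polarized surfaces and weakly Ulrich bundles on polarized varieties in positive characteristic*, arXiv:2610.28456.

[Y] Y. Yoshino, *Cohen–Macaulay modules over Cohen–Macaulay rings*, Cambridge University Press, 1990.
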